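\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aL}{\mathcal{L}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\aD}{\mathcal{D}}
\newcommand{\aH}{\mathcal{H}}
\newcommand{\aI}{\mathcal{I}}
\newcommand{\aN}{\mathcal{N}}
\newcommand{\aO}{\mathcal{O}}
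\newcommand{\aR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oW}{\overline{W}}

\begin{document}

\title[Breakdown beyond order two]{Euler equations with a commutator forcing:\\ breakdown beyond order two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q35, 35B44, 35K65, 35R11}
\keywords{commutator forcing, alignment, fractional dissipation, vacuum, critical thresholds.}

\begin{abstract}
We study the one-dimensional Euler equations with the commutator forcing $\aL(\rho u)-\aL(\rho)u$ of Shvydkoy and Tadmor. For $\aL=-(-\p_{xx})^{\alpha/2}$ with $0<\alpha\leq 2$, all smooth periodic data away from vacuum are known to launch global smooth solutions. We prove that this range is exact. For \emph{every} elliptic action of \emph{any} order $\alpha>2$, local or not, there are smooth, strictly positive data for which vacuum forms in finite time and $u_x$ blows up. Such data accumulate at every symmetric state with a single non-degenerate vacuum point.

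The result includes finite time rupture for the fractional thin film equations $\rho_t=(\rho\,\p_x(-\p_{xx})^{s/2}\rho)_x$ of all orders $s>0$. For these we also find a sharp critical threshold: the solution is global if the Wiener norm of the initial fluctuation is less than the mean density, and no larger multiple of the mean has this property.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Fundamentals. Commutator forcing without a minimum principle}

This paper deals with the system
\begin{equation}\label{e:main}
\left\{
\begin{aligned}
\rho_t+(\rho u)_x&=0,\\
u_t+uu_x&=\aL(\rho u)-\aL(\rho)u,
\end{aligned}\right.\qquad (x,t)\in\T\times\R_+,\quad \T=\R/2\pi\Z,
\end{equation}
introduced by Shvydkoy and Tadmor in \cite{ST2017}. The \emph{action} $\aL$ is a self-adjoint, translation invariant operator. If $\aL f=\int\phi(x-y)(f(y)-f(x))\,dy$ with $\phi\geq0$, then \eqref{e:main} is the hydrodynamic form of Cucker--Smale alignment. For any action, the quantity
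\[
e:=u_x+\aL\rho
\]
satisfies $e_t+(ue)_x=0$. Hence $e/\rho$ is constant along particle paths, and the mass equation becomes a degenerate diffusion,
\begin{equation}\label{e:diff}
\rho_t+u\rho_x=-(e/\rho)\rho^2+\rho\,\aL\rho .
\end{equation}

The program of \cite{ST2017} is to find how far global regularity extends among actions which need be neither bounded nor positive. For bounded kernels it holds under a threshold condition on the data, see \cite{CCTT2016} for $\phi\geq 0$ and \cite{ST2017} for $\phi$ of variable sign. For $\aL=-\Lambda^\alpha$, $\Lambda=(-\p_{xx})^{1/2}$, it holds for all smooth data away from vacuum. This was proved in \cite{ST2017} for $1\leq\alpha\leq2$, and in \cite{DKRT2018,ST2018} for $0<\alpha<1$. There are extensions to general singular kernels \cite{KT2018}, to kernels which turn negative away from the origin \cite{MTX2021}, and to unidirectional flows in several dimensions, see \cite{TX2026} and the references there. The singularities found in \cite{Tan2019,AC2021} start from data which already contain vacuum.

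In each of these regularity results the action obeys a minimum principle, up to a bounded operator. This is what keeps the solution of \eqref{e:diff} positive, and it limits the order of $\aL$ to two. Actions of higher order dissipate more strongly and have the same conservation law, so it is natural to ask whether the limit is only one of method. We show that it is not. We work with the following class.

\begin{assumption}[Elliptic action of order $\alpha$]\label{ass:L}
$\widehat{\aL f}(k)=-\ell(k)\widehat f(k)$, where $\ell$ is real and even, $\ell(0)=0$, and on $[1,\infty)$ the symbol is smooth and satisfies
\[
\ell(\xi)\geq c\,\xi^\alpha,\qquad |\ell^{(i)}(\xi)|\leq C_i\,\xi^{\alpha-i},\quad i=0,1,\ldots,\qquad c>0.
\]
\end{assumption}

\subsection{Examples}
The prototype is $\aL=-\Lambda^\alpha$. A second example is an alignment action, or the Navier--Stokes action $\p_{xx}$, with a small hyper-dissipative correction,
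\begin{equation}\label{e:hyper}
\aL=-\Lambda^{\alpha_0}-c\,\Lambda^{\alpha},\qquad 0<\alpha_0\leq2<\alpha,\quad c>0 .
\end{equation}

The invariant class $e\equiv0$ is of independent interest. For $\aL=-\Lambda^\alpha$ it consists, up to a Galilean change of frame, of the solutions of
\begin{equation}\label{e:film}
\rho_t=(\rho\,\Lambda^{\alpha-2}\rho_x)_x,\qquad u=-\Lambda^{\alpha-2}\rho_x .
\end{equation}
At $\alpha=2$ this is the porous medium equation. For $2<\alpha<4$ it is the fractional thin film equation with linear mobility. This family originates in models of hydraulic fractures, and its nonnegative weak solutions are studied in \cite{IM2011,Tar2015,SV2020}. At $\alpha=4$ it is the case $n=1$ of the thin film equation $h_t+(h^nh_{xxx})_x=0$, which describes a neck of fluid in a Hele-Shaw cell \cite{CDGKSZ1993}.

\subsection{The role of the order. Statement of main results}
We call $(\rho_*,u_*)\in C^\infty(\T)\times C^\infty(\T)$ a \emph{contact state} if $\rho_*$ is even, $u_*$ is odd, and
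\[
\rho_*(0)=0<\rho_*''(0),\qquad \rho_*>0\ \text{ on }\T\setminus\{0\}.
\]
We identify $\T$ with $[-\pi,\pi]$, write $|\cdot|_p$ for the $L^p$-norm, and write $f\simeq g$ if $f/g$ lies between two positive constants.

\begin{theorem}\label{thm:main}
Let $\aL$ be an elliptic action of order $\alpha>2$. There is $j_0=j_0(\alpha)$ with the following property. Given a contact state $(\rho_*,u_*)$, an even integer $j\geq j_0$ and $\eta>0$, there exist $T\in(0,\eta)$ and smooth data with
\[
\rho_0>0,\qquad |\rho_0-\rho_*|_{C^2}+|u_0-u_*|_\infty<\eta,
\]
such that \eqref{e:main} has a unique smooth solution on $[0,T)$, and this solution breaks down at time $T$. Namely, for some $c>0$,
\begin{equation}\label{e:rate}
\rho(0,t)=(c+o(1))(T-t)^j,\qquad u_x(0,t)=\frac{j+o(1)}{T-t},\qquad t\uparrow T .
\end{equation}
Moreover, on $\T\times[0,T)$,
\begin{equation}\label{e:shape}
\rho(x,t)\simeq (T-t)^j+x^2,\qquad |u_x(x,t)|\leq\frac{C}{(T-t)+|x|^{2/j}} .
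\end{equation}
If $u_*'+\aL\rho_*\equiv0$, the solution can be chosen with $e\equiv0$.
\end{theorem}

Together with \cite{ST2017,DKRT2018,ST2018}, this decides the regularity question along the whole fractional scale.

\begin{corollary}
Let $\aL=-\Lambda^\alpha$, $\alpha>0$. Then \eqref{e:main} is globally regular for all smooth data with $\rho_0>0$ if and only if $\alpha\leq2$. For every $\alpha>2$, equation \eqref{e:film} has smooth positive solutions which reach zero in finite time.
\end{corollary}

Applied to \eqref{e:hyper}, the theorem shows that an arbitrarily small amount of \emph{additional} dissipation destroys global regularity. Since $e_0\equiv0$ is allowed, no threshold of the form $\eta_-\leq e_0/\rho_0\leq\eta_+$ restores it. By \eqref{e:shape} the velocity stays bounded in $C^{1-2/j}$ up to the time of breakdown. As $j$ is arbitrarily large, this is essentially optimal, because a Lipschitz velocity cannot create vacuum.

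For \eqref{e:film} there is a critical threshold of another kind, and Theorem~\ref{thm:main} allows us to locate it exactly. Write $\rho=\sum\widehat\rho(k)e^{ikx}$, and let $\overline\rho=\widehat\rho(0)$ be the mean density.

\begin{theorem}\label{thm:CT}
Let $\aL=-\Lambda^\alpha$, $\alpha>2$, and consider smooth data with $\rho_0>0$ and $e_0\equiv0$. If
\begin{equation}\label{e:CT}
\sum_{k\neq0}|\widehat{\rho_0}(k)|<\overline\rho,
\end{equation}
then \eqref{e:main} has a global smooth solution, and $|\rho-\overline\rho|_\infty$ decays exponentially. This is false if $\overline\rho$ in \eqref{e:CT} is replaced by $\lambda\overline\rho$ with any $\lambda>1$.
\end{theorem}

The closest earlier work concerns the local equation $h_t+(h^nh_{xxx})_x=0$. Finite time rupture was proved for $n<\frac12$ in \cite{BBD1995}, and for $0<n<1$ in \cite{Rup2026}. For $n=1$ it was observed numerically in \cite{ABB1996}, and pinch-off in finite or infinite time under a boundary pressure was proved in \cite{CENV2018}. The local case $\alpha=4$ is one member of the scale covered by Theorem~\ref{thm:main}. The point of the theorem is that breakdown needs neither locality, nor the reduction $e\equiv0$, nor any margin above order two.

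Several ingredients of the proof have a history. Our weighted energies are modeled on $\int m^2/\rho$, $m=\rho u$, which is the kinetic energy of \eqref{e:main} and the main tool of \cite{CENV2018}. The construction of Section~\ref{sec:linear} is related to the flatness method of control theory \cite{LMR2000}. Selecting a singular solution by a finite dimensional topological argument is a standard device, see \cite{BK1994,MZ1997}. Wiener norms were used as Lyapunov functionals for fourth order equations in \cite{BrG2018,BaG2019}.

Our singular solutions are selected by $j$ conditions on the data, and we make no claim about their stability. They extend to planar solutions on $\T^n$, but they say nothing about positive kernels in several dimensions.

Section~\ref{sec:scheme} describes the scheme of the proof. Section~\ref{sec:linear} treats a linearized problem, and Section~\ref{sec:bounds} contains the main estimate. Theorems~\ref{thm:main} and~\ref{thm:CT} are proved in Sections~\ref{sec:blowup} and~\ref{sec:global}.

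\section{Formation of vacuum. A general shooting scheme}\label{sec:scheme}

\subsection{The conservation law and a scalar equation}\label{sec:scalar}
Set $s=\alpha-2>0$ and factor the action,
\[
\aL=\p_x^2\aA,\qquad \widehat{\aA f}(k)=k^{-2}\ell(k)\widehat f(k),\quad k\neq0 .
\]
Both $\aA$ and $\aA^{-1}$ are taken to annihilate constants. They preserve parity and are multipliers of orders $s$ and $-s$. We use their classical mapping properties \cite[Ch.~13]{Tay}: in Bessel potential and H\"older spaces,
\begin{equation}\label{e:map}
\aA^{-1}:W^{\lambda,p}\to W^{\lambda+s,p},\qquad \aA^{-1}:C^\lambda\to C^{\lambda+3s/4},\qquad \aA:C^{\lambda+s+1}\to C^\lambda,
\end{equation}
for $\lambda\geq0$ and $1<p<\infty$. We write $\aI f(x)=\int_0^xf(y)\,dy$.

Given the mass equation, the second equation of \eqref{e:main} is equivalent to
\[
w_t+uw_x=0,\qquad w:=u+\aA\rho_x,\qquad w_x=e .
\]
Let $M$ solve $M_t+uM_x=0$ with initial value $\aI\rho_0$. Then $M_x=\rho$, and a relation $w=\Psi(M)$ persists if it holds initially. This leads to the scalar equation
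\begin{equation}\label{e:M}
M_t+\rho u=0,\qquad \rho=M_x,\qquad u=\Psi(M)-\aA\rho_x+W .
\end{equation}
Here $M(x+2\pi,t)=M(x,t)+M_0$, where $M_0$ is the total mass, and $\Psi$ is smooth, odd and $M_0$-periodic. We have inserted a given smooth periodic drift $W(x,t)$, which will serve as a control. On a time interval where $W=0$, the smooth solutions of \eqref{e:M} are precisely the smooth solutions of \eqref{e:main} whose data satisfy $w=\Psi(M)$.

\subsection{Local well-posedness}

\begin{lemma}\label{l:local}
Let $W$ be smooth on $\T\times[t_0,t_1]$ and let $M(\cdot,t_0)=\aI\rho_0$ with $\rho_0$ smooth and positive.
\begin{itemize}
\item[(a)] Equation \eqref{e:M} has a unique local smooth solution with $\rho>0$. If $\rho_0$ is even and $W$ is odd, then $\rho$ is even, $u$ is odd and $M=\aI\rho$.
\item[(b)] As long as $|1/\rho|_\infty+|\rho|_{C^1}+|u|_\infty\leq C_0$, all derivatives of the solution are bounded in terms of $C_0$, $t_1-t_0$ and norms of $\rho_0,\Psi,W$, and the solution can be continued.
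\item[(c)] The set of $W$ for which the solution exists on $[t_0,t_1]$ is open in $C^\infty$, and on it the solution depends continuously on $W$ in $C^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v=-\aA\rho_x$, $V=\Psi(M)+W$ and $E_k=\int\p_x^k\rho\,\aA\p_x^k\rho\simeq|\rho|^2_{\dot H^{k+s/2}}$, $k\geq1$. Then
\[
\tfrac12\dot E_k+\int\rho\,|\p_x^kv|^2=-\int\big([\p_x^k,\rho]v+\p_x^k(\rho V)\big)\p_x^kv .
\]
By the Moser inequalities, the expression in parentheses is bounded in $L^2$ by $C(1+|v|_{H^{k-1}}+|\rho|_{H^k})$, with $C$ depending on $C_0$. Interpolating $|v|_{H^{k-1}}$ between $|v|_2$ and $|\p_x^kv|_2$, we obtain $\dot E_k\leq C(1+E_k)$. This gives the bounds in (b).

The same estimate holds for the Fourier--Galerkin truncations of \eqref{e:M}. For large $k$, $E_k$ controls $|\rho|_{C^1}$, $|u|_\infty$ and $|\rho_t|_\infty$. So the truncated solutions stay positive and bounded in every $H^k$ on a common time interval, and existence follows by compactness.

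If $\widetilde M$ solves \eqref{e:M} with drift $\widetilde W$, then $Z=M-\widetilde M$ satisfies
\[
\rho^{-1}(Z_t+\widetilde uZ_x)=\aL Z-\Psi(M)+\Psi(\widetilde M)-W+\widetilde W .
\]
Testing with $Z$ gives $\frac{d}{dt}\int Z^2/\rho\leq C\int Z^2/\rho+C|W-\widetilde W|_2^2$. This proves uniqueness, and hence the symmetry. Combined with (b), interpolation and a continuity argument in time, it also proves (c).
\end{proof}

\subsection{The scheme --- contact of high order}
We place the breakdown at $t=0$ and work on an interval $I=[-\tau,0]$. The control will vanish on $[-\e,0]$, and the data in Theorem~\ref{thm:main} will be the state reached at $t=-\e$. There are three steps.

\medskip\noindent
$\bullet$ Step \#1 (\emph{The height of the neck is free}). We construct a background density $R\simeq x^2$ and linearize around it. If the perturbation $g$ has height $g(0,t)=d(t)$, the mass balance near $x=0$ requires $\aA g$ to behave like a multiple of $\dot d\,\log|x|$. Since $s>0$, such a $g$ is continuous, and $d$ can be prescribed at will. This is the mechanism that is absent for $\alpha\leq2$.

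\medskip\noindent
$\bullet$ Step \#2 (\emph{Slow necks follow the linear theory}). Let $\rho=R+\e g$, with a neck of height comparable to $\e\delta(t)$. If $\delta^{1/j}$ is Lipschitz, a time derivative costs at most a factor $|x|^{-2/j}$. For large $j$ this loss is absorbed by the margin $s>0$, however small. The result is a linear approximation of $\delta$ in $C^j$, \emph{uniformly in $\min\delta$}.

\medskip\noindent
$\bullet$ Step \#3 (\emph{Closing the neck}). By a degree argument we adjust $j$ parameters so that $\delta(t)=\sigma+O(t^j)$. Such necks are slow. We lower $\sigma$ from $1$ to $0$.

\medskip
The exponents are fixed as follows. Choose an integer $\nu\geq2$ with $2\nu s\geq3$, and set
\begin{equation}\label{e:par}
\beta=\frac1{2\nu},\qquad \kappa=\frac\beta2,\qquad j_0=8\nu(\nu+3),\qquad K=j+\nu+2,\qquad q=K+1-j=\nu+3 .
\end{equation}
For $j\geq j_0$ we then have
\begin{equation}\label{e:par2}
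3\beta\leq s,\qquad \kappa<s/2,\qquad q\leq j,\qquad 2q/j\leq\kappa .
\end{equation}

We also fix $\Psi$. The map $M_*=\aI\rho_*$ is an odd homeomorphism of $\R$. With $w_*=u_*+\aA\rho_*'$, the function $w_*\circ M_*^{-1}$ is continuous, odd and $M_0$-periodic, where $M_0=\int_\T\rho_*$. We take for $\Psi$ a mollification of it, so that
\begin{equation}\label{e:Psi}
|\Psi(M_*)-\aA\rho_*'-u_*|_\infty<\eta/2 .
\end{equation}
If $u_*'+\aL\rho_*\equiv0$, then $w_*$ is constant and odd, so $\Psi=0$.

\section{The linearized equation near a vacuous background}\label{sec:linear}

\subsection{The background}
Let $R=\sum_{i=0}^{K+2}R_it^i/i!$ be the Taylor polynomial of the formal solution of \eqref{e:M} with $W=0$ and $\rho|_{t=0}=\rho_*$. Thus $R_0=\rho_*$ and
\[
R_{i+1}=-\p_x\sum_{l\leq i}\binom il R_l\,\p_t^{i-l}\big(\Psi(\oM)-\aA R_x\big)\big|_{t=0},\qquad \oM=\aI R,
\]
where the right side involves only $R_0,\dots,R_i$. By induction each $R_i$ is smooth, even and $O(x^2)$, and it has mean zero for $i\geq1$. So $R/\rho_*$ is smooth and equals $1$ at $t=0$. We fix $\tau,c_*\in(0,1]$ such that
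\begin{equation}\label{e:R}
R\geq2c_*x^2,\qquad |\p_t^iR|\leq Cx^2\quad(i\geq0)\qquad\text{on }\T\times I,\quad I=[-\tau,0].
\end{equation}
The functions
\[
U=-\oM_t/R,\qquad \oW=U-\Psi(\oM)+\aA R_x
\]
are smooth, odd and periodic. The pair $(R,U)$ satisfies \eqref{e:M} with drift $\oW$, and by the choice of the $R_i$,
\begin{equation}\label{e:flatW}
\p_t^k\oW|_{t=0}=0,\qquad k\leq K+1 .
\end{equation}

\subsection{The equation for a perturbation}
Let $\rho=R+\e g$ and $W=\oW+\e f$, where $g$ is even with mean zero. Put
\[
N=\aI g,\qquad \aD g=N_t+Ug,\qquad \Psi_\e(N)=\frac{\Psi(\oM+\e N)-\Psi(\oM)}\e,\qquad b=\Psi'(\oM).
\]
The first equation in \eqref{e:M} says that
\begin{equation}\label{e:u}
u=U-\e\,\aD g/\rho .
\end{equation}
Hence, for $\rho>0$, \eqref{e:M} is equivalent to
\begin{equation}\label{e:E}
\frac{\aD g}{\rho}-\aA g_x+\Psi_\e(N)+f=0 .
\end{equation}
Note that $\aA g_x=\aL N$. The linearization of \eqref{e:E} is
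\begin{equation}\label{e:Lin}
\aH G-\aA G_x+F=0,\qquad \aH G:=\frac{\aD G}{R}+b\,\aI G .
\end{equation}
Below, $\aH G$ is odd and $O(1/|x|)$. We understand \eqref{e:Lin} as tested against smooth odd functions, so that all integrals converge absolutely.

Let $\gamma$ solve $\gamma_t+(U\gamma)_x=0$ on $I$ with $\gamma(x,0)=\cos x$. It is smooth, even and has mean zero. Since $U(0,t)=0$,
\[
\aD\gamma=0,\qquad \gamma(0,t)>0 .
\]
Finally, let $I_0=[-\tau,-\tau/2]$, and fix a smooth $\chi:I\to[0,1]$ with $\chi=0$ on $I_0$ and $\chi=1$ on $[-\tau/4,0]$.

\subsection{Solutions with a prescribed height}

\begin{lemma}\label{l:lin}
Let $d\in C^\infty(I)$ be constant on $I_0$. There exist an even, mean zero $G\in C^\infty(I;C^{3s/4}(\T))$ and an odd $F\in C^\infty(I;C(\T))$, both linear in $d$, which satisfy \eqref{e:Lin} and
\[
G(0,t)=d(t)\gamma(0,t),\qquad G=d\gamma\ \text{ on }I_0,\qquad \p_t^kF|_{t=0}=0\quad(k\leq K).
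\]
\end{lemma}

\begin{proof}
For $\lambda>0$, let $X^\lambda$ be the space of even, mean zero functions in $C^\infty(I;C^\lambda(\T))$ which vanish at $x=0$. We claim that
\begin{equation}\label{e:gain}
g\in X^\lambda\ \Longrightarrow\ \aI\aH g\in C^\infty(I;C^\lambda(\T)).
\end{equation}
Only the term $\aD g/R$ near $x=0$ needs attention. There it equals $h/x$, where
\[
h=\frac{x^2}{R}\Big(\int_0^1g_t(rx,t)\,dr+\frac Ux\,g\Big)
\]
is of class $C^\lambda$ and vanishes at $x=0$. The primitive of $h/x$ is $\int_0^1h(rx,t)\,dr/r$, and $|h(r\,\cdot)|_{C^\lambda}\leq Cr^{\min\{\lambda,1\}}|h|_{C^\lambda}$. The same applies to time derivatives. Since $\aH g$ is odd, its primitive is even and periodic, and \eqref{e:gain} follows.

\smallskip
\emph{Making the force regular.} Start with $g^0=d\gamma$. For a suitable smooth $a(t)$,
\[
\frac{\aD g^0}R=\dot d\,\frac{\aI\gamma}R=\dot d\,\p_x\Big(a(t)\log\big|\sin\tfrac x2\big|+\text{a smooth even function}\Big).
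\]
The logarithm lies in every $L^p$, $p<\infty$. By \eqref{e:map} and the Sobolev embedding, there is an even, mean zero $h^0\in C^\infty(I;C^{3s/4})$ with $\aA h^0_x=\aD g^0/R$. Define recursively
\[
g^{l+1}=h^l-c_l\gamma,\qquad c_l(t)=\frac{h^l(0,t)}{\gamma(0,t)},\qquad h^{l+1}=\aA^{-1}\aI\aH g^{l+1},\qquad l\geq0 .
\]
By \eqref{e:gain} and \eqref{e:map}, $g^l\in X^{3sl/4}$ for $l\geq1$. These functions vanish on $I_0$, where $\dot d=0$. For $G^1=g^0+\dots+g^L$ the sum telescopes,
\[
-F^1:=\aH G^1-\aA G^1_x=b\,\aI g^0+\aH g^L+\Big(\sum_{l<L}c_l-d\Big)\aA\gamma_x .
\]
By \eqref{e:gain}, $F^1\in C^\infty(I;C^{3sL/4-1})$ for large $L$.

\smallskip
\emph{Making the force flat.} Let $G^2$ be the Taylor polynomial of degree $K+1$ in $t$ of the formal solution of
\[
G^2_t=\p_x\big[R\,(\aA G^2_x-b\,\aI G^2+F^1)-UG^2\big],\qquad G^2|_{t=0}=0 .
\]
Each new coefficient costs at most $\alpha+1$ derivatives. We fix $L$ so large that all coefficients lie in $C^{\alpha+1}$. They are even and have mean zero. They vanish at $x=0$ by induction, because $R=O(x^2)$ and $U=O(x)$. Thus $G^2\in X^{\alpha+1}$. Set
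\[
G=G^1+\chi G^2,\qquad F=F^1-\aH(\chi G^2)+\chi\,\aA G^2_x .
\]
Near $t=0$, the function $RF$ is the primitive of the residual of the equation for $G^2$. Hence $\p_t^kF|_{t=0}=0$ for $k\leq K$. The other assertions are clear.
\end{proof}

\subsection{The controls}
For $\ba=(a_0,\dots,a_{j-1})\in(-2,2)^j$ set
\[
d_\ba(t)=1-\chi(t)+\chi(t)\Big(t^j+\sum_{i<j}a_it^i\Big),
\]
and let $G_\ba,F_\ba$ be given by Lemma~\ref{l:lin}. They are affine in $\ba$, so all their norms are bounded uniformly in $\ba$.

Put $f^0_\e=\aA\gamma_x-\Psi_\e(\aI\gamma)$ and $f^0=\aA\gamma_x-b\,\aI\gamma$. Then $f^0_\e\to f^0$ in $C^\infty$ as $\e\to0$, and $F_\ba=f^0$ on $I_0$. Let $\mathcal J_\e$ be convolution in $x$ with a smooth even mollifier at scale $\e$. Let $\zeta$ be smooth, with $\zeta=1$ on $(-\infty,-2]$ and $\zeta=0$ on $[-1,0]$. For $\e<\tau/8$ define the smooth odd drift
\begin{equation}\label{e:W}
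W=\zeta(t/\e)\Big[\oW+\e(1-\chi)f^0_\e+\e\,\mathcal J_\e\big(F_\ba-(1-\chi)f^0\big)\Big].
\end{equation}
It vanishes on $[-\e,0]$. On $[-2\e,0]$ we have $\p_t^k\oW=O(\e^{K+2-k})$ by \eqref{e:flatW}, and $\p_t^kF_\ba=O(\e^{K+1-k})$, for $k\leq K$. Therefore $f=(W-\oW)/\e$ satisfies, uniformly in $t\in I$ and in $\ba$,
\begin{equation}\label{e:f}
|\p_t^kf|_\infty\leq C\quad(k\leq K),\qquad |W_x|_\infty\leq C,\qquad |f-F_\ba|_\infty\to0\ \text{ as }\e\to0 .
\end{equation}

From now on, $\rho=R+\e g$ is the solution of \eqref{e:M} with the drift \eqref{e:W} and with density $R+\e\gamma$ at $t=-\tau$. For small $\e$, $R+\e\gamma$ is positive on $\T\times I_0$. On $I_0$ we have $f=f^0_\e$, so $\gamma$ solves \eqref{e:E}. By uniqueness,
\begin{equation}\label{e:start}
g=\gamma=G_\ba\qquad\text{on }I_0 .
\end{equation}

\section{Uniform bounds near vacuum}\label{sec:bounds}

Define the normalized height of the neck,
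\[
\delta(t)=\frac{g(0,t)}{\gamma(0,t)}=\frac{\rho(0,t)}{\e\gamma(0,t)} .
\]
On an interval $J$ of existence, we measure the distance to the linear theory by
\[
\aN(J)=\sup_{t\in J}\Big\{\max_{i\leq j}|\p_t^i(g-G_\ba)|_\infty+\max_{i\leq j}|\p_t^i(\delta-d_\ba)|+\e|g_{xx}|_\infty\Big\}.
\]

\begin{proposition}\label{p:main}
For every $B\geq1$ there are a constant $C$ and a function $\theta(\e)$, tending to $0$ as $\e\to0$, such that the following holds for all small $\e$, all $\ba$, and all $t_1\in[-\tau/2,0]$. Suppose that the solution is smooth and positive on $J=[-\tau,t_1]$, and that
\begin{equation}\label{e:hyp}
\aN(J)\leq c_*,\qquad |\dot\delta|\leq B\delta^{1-1/j}\ \text{ on }J .
\end{equation}
Then, on $J$,
\begin{gather}
C^{-1}(\e\delta+x^2)\leq\rho\leq C(\e\delta+x^2),\qquad |u_x|\leq\frac C{\delta^{1/j}+|x|^{2/j}},\label{e:c1}\\
|\rho|_{C^2}+|u|_\infty+|\delta|_{C^{j+1}(J)}\leq C,\label{e:c2}\\
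\aN(J)+|\rho-R|_{C^2}+|u-U|_\infty\leq\theta(\e).\label{e:c3}
\end{gather}
\end{proposition}

The proof occupies the rest of this section. No constant depends on $\e$, $\ba$, $t_1$ or $\min\delta$. Integer subscripts on $g,N,\rho$ denote time derivatives, and $D_l=\p_t^l\aD g$. We use Hardy's inequality $|\aI h/x|_p\leq C_p|h|_p$, $1<p<\infty$. We also use the Landau--Kolmogorov inequality on an interval of length $h$,
\begin{equation}\label{e:LK}
\sup|y^{(i)}|\leq C_n\big(h^{-i}\sup|y|+h^{n-i}\sup|y^{(n)}|\big),\qquad 0\leq i\leq n .
\end{equation}

\subsection{Pointwise bounds via a local time scale}
By \eqref{e:hyp}, $|g_i|\leq C$ for $i\leq j$, and $\delta\leq C$. Since $g$ is even, also $\e|g(x,t)-g(0,t)|\leq c_*x^2/2$. With \eqref{e:R} this gives
\begin{equation}\label{e:geo}
\rho\simeq\e\delta+x^2,\qquad |\rho_x|\leq C|x| .
\end{equation}
Introduce the time scale
\[
\omega(x,t)=\min\big\{1,\ (\delta(t)+x^2/\e)^{1/j}\big\}.
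\]
It is nondecreasing in $|x|$, and by \eqref{e:hyp} it is Lipschitz in $t$ with constant $B$. Moreover,
\begin{equation}\label{e:omega}
|g|\leq C\omega^j,\qquad \e\omega^j\leq C\rho,\qquad \omega\geq c\,(\delta^{1/j}+|x|^{2/j}).
\end{equation}

Fix $(x,t)$, and take a subinterval of $J$ which contains $t$ and has length $\frac\tau2\omega(x,t)$. On it, $\omega(x,\cdot)\leq C\omega(x,t)$. So \eqref{e:LK} with $n=j$ yields $|g_i|\leq C\omega^{j-i}$ for $i\leq j$. Using \eqref{e:R}, \eqref{e:omega}, the monotonicity of $\omega$, and $|\p_t^iU|\leq C|x|$, we deduce
\begin{equation}\label{e:low}
\frac{|\rho_i|}\rho\leq C\omega^{-i},\qquad |D_{i-1}|\leq C|x|\,\omega^{j-i},\qquad 1\leq i\leq j .
\end{equation}

\subsection{Control over the shape of the neck}
By \eqref{e:u}, \eqref{e:omega} and \eqref{e:low},
\[
|u-U|\leq C\,\frac{\e|x|\omega^{j-1}}\rho\leq C\min\Big\{\frac{|x|}\omega,\ \frac\e{|x|}\Big\}.
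\]
As $|x|/\omega\leq C|x|^{1-2/j}$, the right side tends to zero uniformly with $\e$. In particular $|u|\leq C|x|/\omega$. The mass equation and \eqref{e:geo} now give
\[
|u_x|=\frac{|\rho_t+u\rho_x|}\rho\leq\frac C\omega .
\]
This completes \eqref{e:c1}.

Next, $\aL\rho=\Psi'(M)\rho+W_x-u_x$ is bounded by $C|x|^{-2/j}$, and hence is bounded in $L^{1/\beta}$. By \eqref{e:map} and \eqref{e:par2}, $\rho$ is bounded in $W^{\alpha,1/\beta}\subset C^{2+\beta}$. Since $|\rho-R|_\infty\leq C\e$, interpolation shows that
\begin{equation}\label{e:C2}
\e|g|_{C^2}=|\rho-R|_{C^2}\leq C\e^{\beta/(2+\beta)} .
\end{equation}

\subsection{Control over $K$ time derivatives via the energy}\label{s:energy}
Differentiate \eqref{e:E} $k$ times in $t$, where $0\leq k\leq K$:
\begin{equation}\label{e:Ek}
\frac{N_{k+1}}\rho-\aL N_k+\aR_k=0,
\end{equation}
\[
\aR_k=\frac{\p_t^k(Ug)}\rho+\p_t^k\big(\Psi_\e(N)+f\big)+\sum_{l<k}\binom klD_l\,\p_t^{k-l}\frac1\rho .
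\]
We claim that
\begin{equation}\label{e:rem}
|x\,\aR_k|\leq C|x|^{-\kappa}\,Y_k,\qquad Y_k:=1+\sum_{i\leq k}\Big(|g_i|+\Big|\frac{N_i}x\Big|\Big).
\end{equation}

For the first term of $\aR_k$ this follows from $x^2\leq C\rho$, and for $f$ from \eqref{e:f}. The expression $\Psi_\e(N)$ is a smooth function of $(x,t,N)$, uniformly in $\e$ for bounded $N$. Its $k$-th time derivative is a sum of products of the $N_i$ of total order at most $K<2j$, with bounded coefficients. At most one factor has order above $j$, and the others are bounded. So this term is at most $CY_k$.

After multiplication by $x$, the last sum is a combination of the products
\[
\Pi=\frac{xD_{i_0-1}}\rho\prod_{m=1}^n\frac{\rho_{i_m}}\rho,\qquad 1\leq i_m\leq k,\qquad i_0+\dots+i_n=k+1\leq j+q .
\]
Since $q\leq j$, at most one index exceeds $j$, and \eqref{e:low} applies to all the others. There are three cases.
\begin{itemize}
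\item If no index exceeds $j$, then $|\Pi|\leq C\omega^{j-k-1}\leq C\omega^{-q}$.
\item If $i_0>j$, then $|D_{i_0-1}|\leq C|x|Y_k$. Hence $|\Pi|\leq CY_k\,\omega^{-(k+1-i_0)}\leq CY_k\,\omega^{-q}$.
\item If, say, $i_1>j$, then $|\rho_{i_1}|/\rho\leq C+\e|g_{i_1}|/\rho\leq C\omega^{-j}Y_k$. The remaining factors contribute $C\omega^{j-(k+1-i_1)}$. Again $|\Pi|\leq CY_k\,\omega^{-q}$.
\end{itemize}
By \eqref{e:omega} and \eqref{e:par2}, $\omega^{-q}\leq C|x|^{-\kappa}$. This proves \eqref{e:rem}.

Now test \eqref{e:Ek} with $N_k$ and sum over $k$. Since $N_k^2|\rho_t|/\rho^2\leq C\omega^{-1}(N_k/x)^2$, we get
\begin{equation}\label{e:energy}
\frac{d}{dt}\sum_{k\leq K}\int\frac{N_k^2}\rho+c\sum_{k\leq K}|N_k|^2_{H^{\alpha/2}}\leq C\int|x|^{-\kappa}Y_K^2 .
\end{equation}
Let $1/p=1/2-\kappa$. For any odd $Z\in H^{\alpha/2}$, the inequalities of H\"older, Hardy and Sobolev, followed by interpolation, give
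\begin{equation}\label{e:absorb}
\int|x|^{-\kappa}\Big(Z_x^2+\frac{Z^2}{x^2}\Big)\leq C|Z_x|_p^2\leq C|Z|^2_{H^{1+\kappa}}\leq\lambda|Z|^2_{H^{\alpha/2}}+C_\lambda\int\frac{Z^2}\rho
\end{equation}
for every $\lambda>0$. Here we used $1+\kappa<\alpha/2$ and $\rho\leq C$. We apply \eqref{e:absorb} to each $N_k$ on the right of \eqref{e:energy}. At $t=-\tau$ we have $N_k=\p_t^k\aI\gamma=O(|x|)$ by \eqref{e:start}, so the initial energy is bounded. Gr\"onwall's lemma yields $\int_J|g_k|_2^2\,dt\leq C$ for $k\leq K$. Integrating in time,
\begin{equation}\label{e:L2}
\sup_J|g_k|_2\leq C,\qquad k\leq K-1 .
\end{equation}

\subsection{Control over $j+1$ time derivatives in $C^\beta$}
We now read \eqref{e:Ek} as an elliptic equation. By \eqref{e:rem},
\begin{equation}\label{e:ell}
|x\,(\aA g_i)_x|\leq C|x|^{-\kappa}Y_{i+1},\qquad i<K .
\end{equation}
For an even, mean zero function $P$ and $1<r<\infty$,
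\begin{equation}\label{e:dual}
|P|_r\leq2|P-P(\pi)|_r\leq2r\,|xP_x|_r .
\end{equation}
The second inequality follows by integrating $\int_0^\pi|P-P(\pi)|^r\,dx$ by parts.

Suppose that $g_0,\dots,g_{k+1}$ are bounded in $L^p$ on $J$, where $1/p=m\beta$ and $1\leq m\leq\nu$. Since $|x|^{-\kappa}\in L^{1/\beta}$, the right side of \eqref{e:ell} is bounded in $L^r$ for $i\leq k$, with $1/r=(m+1)\beta<1$. By \eqref{e:dual} and \eqref{e:map}, $g_0,\dots,g_k$ are bounded in $W^{s,r}\subset W^{3\beta,r}$. If $m\geq2$, this space embeds in $L^{\tilde p}$ with $1/\tilde p=(m-1)\beta$. If $m=1$, it embeds in $C^\beta$.

We start from \eqref{e:L2}, where $m=\nu$, and repeat this step $\nu$ times. As $K-1-\nu=j+1$, we obtain
\begin{equation}\label{e:Cb}
\sup_J|g_i|_{C^\beta}\leq C,\qquad i\leq j+1 .
\end{equation}
This completes \eqref{e:c2}.

\subsection{Comparison with the linear solution}
Let $z=g-G_\ba$ and $Z=\aI z$. Subtract \eqref{e:Lin} from \eqref{e:E} and use $\Psi_\e(N)=bN+O(\e)$:
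\begin{equation}\label{e:Z}
\frac{Z_t}\rho-\aL Z=-\frac{Uz}\rho-bZ+\mathcal E,\qquad \mathcal E=\frac{\aD G_\ba}R\,\frac{\e g}\rho+F_\ba-f+O(\e).
\end{equation}
We have $|\aD G_\ba|\leq C|x|$, and $\e|g|/\rho\leq C\min\{1,\e/x^2\}$ by \eqref{e:omega}. Together with \eqref{e:f}, this shows that $\sup_J|x\,\mathcal E|_2\to0$ as $\e\to0$.

Since $C^{3s/4}\subset H^{s/2}$, the odd function $Z$ lies in $H^{\alpha/2}$. By density and Hardy's inequality it is an admissible test function in \eqref{e:Z}. As in Section~\ref{s:energy},
\[
\frac d{dt}\int\frac{Z^2}\rho+c|Z|^2_{H^{\alpha/2}}\leq C\int|x|^{-\kappa}\Big(z^2+\frac{Z^2}{x^2}\Big)+|x\,\mathcal E|_2^2 .
\]
By \eqref{e:start}, $Z=0$ at $t=-\tau$. Hence \eqref{e:absorb} and Gr\"onwall's lemma give $\sup_J|Z|_2\to0$.

By \eqref{e:Cb}, $z$ and its time derivatives up to order $j+1$ are bounded in $C^\beta$. Mollification in $x$ at a scale $h$ gives $|z|_\infty\leq C(h^{-3/2}|Z|_2+h^\beta)$, so $z\to0$ uniformly. Then \eqref{e:LK} with $n=j+1$ shows that $\p_t^iz\to0$ uniformly for $i\leq j$. All these limits are uniform in $\ba$ and $t_1$. Finally, $\delta-d_\ba=z(0,\cdot)/\gamma(0,\cdot)$. Together with \eqref{e:C2}, this proves \eqref{e:c3} and the proposition. \qed

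\section{Finite time breakdown: actions of order $\alpha>2$}\label{sec:blowup}

In this section we prove Theorem~\ref{thm:main}. Set
\[
c_1=(\tau/4)^j,\qquad \mu=\min\Big\{c_*,\frac{c_1}{4j+2}\Big\},\qquad B=\max\Big\{4j,\ \frac2{c_1}\Big(1+\sup_{\ba,t}|\dot d_\ba|\Big)\Big\}.
\]
With this choice, if $\aN\leq\mu$, the second condition in \eqref{e:hyp} holds wherever $\delta\geq c_1/2$. We \emph{fix} $\e<\eta$ so small that Proposition~\ref{p:main} applies and
\begin{equation}\label{e:eps}
\begin{gathered}
\theta(\e)\leq\min\{\mu/2,\eta/4\},\qquad \e\sup|\gamma_{xx}|<\mu,\\
|R(\cdot,-\e)-\rho_*|_{C^2}+|U(\cdot,-\e)-U(\cdot,0)|_\infty\leq\eta/4 .
\end{gathered}
\end{equation}

Let $\aO$ be the set of $\ba\in(-2,2)^j$ for which the solution is smooth and positive on all of $I$, with $\aN(I)<\mu$. By Lemma~\ref{l:local}(c), $\aO$ is open and the map
\[
\Phi:\aO\to\R^j,\qquad \Phi(\ba)=\Big(\frac{\delta^{(i)}(0)}{i!}\Big)_{0\leq i<j}
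\]
is continuous. We use the maximum norm on $\R^j$. Since $a_i=d_\ba^{(i)}(0)/i!$,
\begin{equation}\label{e:id}
|\Phi(\ba)-\ba|<\mu\qquad\text{on }\aO .
\end{equation}
Our aim is to solve $\Phi(\ba)=\by_\sigma:=(\sigma,0,\dots,0)$ for every $\sigma\in(0,1]$.

\subsection{Necks with contact of high order are slow}

\begin{lemma}\label{l:slow}
If $\ba\in\aO$ and $\Phi(\ba)=\by_\sigma$ with $0<\sigma\leq1$, then
\begin{equation}\label{e:delta}
\sigma+\tfrac12t^j\leq\delta\leq\sigma+2t^j\ \text{ on }[-\tau/4,0],\qquad \delta\geq c_1/2\ \text{ on }[-\tau,-\tau/4],
\end{equation}
and \eqref{e:hyp} holds on $I$. For each $\sigma_1\in(0,1]$, the set
\[
\Sigma=\{\ba\in\aO:\ \Phi(\ba)=\by_\sigma\text{ for some }\sigma\in[\sigma_1,1]\}
\]
is compact.
\end{lemma}

\begin{proof}
On $[-\tau/4,0]$ we have $d_\ba^{(j)}=j!$, so $\frac12\leq\delta^{(j)}/j!\leq2$. Since $j$ is even, Taylor's formula gives the first part of \eqref{e:delta}. It also gives $|\dot\delta|\leq2j|t|^{j-1}\leq4j\delta^{1-1/j}$ on this interval. On $[-\tau,-\tau/4]$ we have $d_{\by_\sigma}\geq c_1$, and by \eqref{e:id}, $|\delta-d_{\by_\sigma}|\leq(j+1)\mu\leq c_1/2$. This proves \eqref{e:delta} and \eqref{e:hyp}.

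Let $\ba_n\in\Sigma$. By \eqref{e:id}, a subsequence converges to some $\ba\in(-2,2)^j$. By \eqref{e:delta} and Proposition~\ref{p:main}, the corresponding solutions satisfy
\[
\rho\geq c\,\e\min\{\sigma_1,c_1\},\qquad |\rho|_{C^1}+|u|_\infty\leq C,\qquad \aN(I)\leq\mu/2 .
\]
By Lemma~\ref{l:local}(b), a further subsequence converges in $C^\infty$. The limit is the solution with parameter $\ba$, and it obeys the same bounds. Hence $\ba\in\aO$, and $\ba\in\Sigma$ by continuity.
\end{proof}

\subsection{Lowering the neck}

\begin{lemma}\label{l:degree}
For every $\sigma_1\in(0,1]$ there is $\ba\in\aO$ with $\Phi(\ba)=\by_{\sigma_1}$.
\end{lemma}

\begin{proof}
We first show that the cube $Q=\{|\ba-\by_1|\leq2\mu\}$ lies in $\aO$. Let $\ba\in Q$. By \eqref{e:start} and \eqref{e:eps}, the solution exists on $I_0$ and $\aN(I_0)<\mu$. Consider any interval of existence $J=[-\tau,t_1]\supset I_0$ with $\aN(J)\leq\mu$. Since $d_{\by_1}\geq1$, we have $\delta\geq1-(2j+1)\mu\geq\frac12$ on $J$. So \eqref{e:hyp} holds, and Proposition~\ref{p:main} gives $\aN(J)\leq\mu/2$, together with the bounds required in Lemma~\ref{l:local}(b). By continuity in $t_1$, the solution extends to $I$ and $\ba\in\aO$.

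The set $\Sigma\cup Q$ is a compact subset of $\aO$. Choose an open neighborhood $\mathcal V$ of it whose closure lies in $\aO$. The segment $\{\by_\sigma:\sigma_1\leq\sigma\leq1\}$ does not meet $\Phi(\p\mathcal V)$, so the Brouwer degree is constant along it. By \eqref{e:id}, all preimages of $\by_1$ lie in the interior of $Q$, and the linear homotopy from $\Phi$ to the identity avoids $\by_1$ on $\p Q$. Therefore
\[
\deg(\Phi,\mathcal V,\by_{\sigma_1})=\deg(\Phi,\mathcal V,\by_1)=\deg(\Phi,\operatorname{int}Q,\by_1)=1 .\qedhere
\]
\end{proof}

\subsection{Passage to the limit}
Take $\sigma_n\downarrow0$ and $\ba_n\in\aO$ with $\Phi(\ba_n)=\by_{\sigma_n}$. By \eqref{e:id} we may assume that $\ba_n\to\ba\in(-2,2)^j$. Proposition~\ref{p:main} applies to the corresponding solutions, with constants independent of $n$. By \eqref{e:delta} and \eqref{e:c1}, their densities are bounded below on every interval $[-\tau,t_1]$ with $t_1<0$. By Lemma~\ref{l:local}(b), a subsequence converges in $C^\infty$ on each such interval. The limit is a smooth positive solution of \eqref{e:M} on $[-\tau,0)$, and it satisfies \eqref{e:c1} and \eqref{e:c3}.

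On $[-\e,0)$ the control vanishes, so the limit solves \eqref{e:main} there. By Section~\ref{sec:scalar} and Lemma~\ref{l:local}(a), it is the only smooth solution with its data at $t=-\e$. Since $U(\cdot,0)=\Psi(M_*)-\aA\rho_*'$, the bounds \eqref{e:Psi}, \eqref{e:c3} and \eqref{e:eps} show that these data are within $\eta$ of $(\rho_*,u_*)$. If $\Psi=0$, then $e\equiv0$.

By \eqref{e:c2} we may also assume that the heights $\delta_n$ converge in $C^j(I)$. Their limit $\delta$ satisfies
\[
\delta^{(i)}(0)=0\quad(i<j),\qquad \tfrac12\leq\delta^{(j)}/j!\leq2\ \text{ on }[-\tau/4,0].
\]
Thus $\delta=(c+o(1))t^j$ and $\dot\delta=(jc+o(1))t^{j-1}$ for some $c>0$. Now $\rho(0,t)=\e\gamma(0,t)\delta(t)$, and $u_x(0,t)=-\p_t\log\rho(0,t)$ because $u(0,t)=0$. After shifting time by $T=\e$, this is \eqref{e:rate}, and \eqref{e:shape} follows from \eqref{e:c1}. Theorem~\ref{thm:main} is proved. \qed

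\section{Global existence: sub-critical densities, $\aL=-\Lambda^\alpha$}\label{sec:global}

It remains to prove Theorem~\ref{thm:CT}. Since $e_0\equiv0$, the function $w$ is constant, and we remove it by a Galilean change of frame. We are left with \eqref{e:film}, to which Lemma~\ref{l:local} applies with $\Psi=W=0$. In Fourier variables,
\[
\frac d{dt}\widehat\rho(k)=-\overline\rho\,|k|^\alpha\widehat\rho(k)-\frac12\sum_{\substack{l+m=k\\ l,m\neq0}}\Gamma(l,m)\widehat\rho(l)\widehat\rho(m),\qquad \Gamma(l,m)=(l+m)\big(l|l|^s+m|m|^s\big).
\]
The function $l\mapsto l|l|^s$ is odd and increasing, so $\Gamma\geq0$. We can therefore take absolute values and then undo the symmetrization. With $\varrho_k=|\widehat\rho(k)|$ and $S_r=\sum_{k\neq0}|k|^r\varrho_k$, we get for a.e.\ $t$
\begin{equation}\label{e:Sr}
\dot S_r\leq-\overline\rho\,S_{r+\alpha}+\sum_{l,m\neq0}(l+m)|l+m|^r\,l|l|^s\varrho_l\varrho_m .
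\end{equation}

For $r=0$ the last sum equals $S_0S_\alpha$, because $\sum m\varrho_m=0$. Hence
\[
\dot S_0\leq-(\overline\rho-S_0)S_\alpha .
\]
Under \eqref{e:CT}, let $c_0=\overline\rho-S_0(0)>0$. It follows that, on the interval of existence,
\[
S_0(t)\leq S_0(0)e^{-c_0t},\qquad \rho\geq c_0,\qquad \int S_\alpha\,dt\leq S_0(0)/c_0 .
\]

For $r\geq1$ we use $\big|(l+m)|l+m|^r-l|l|^r\big|\leq C(|m||l|^r+|m|^{r+1})$ in \eqref{e:Sr}. This gives
\[
\dot S_r\leq-c_0S_{r+\alpha}+C\big(S_1S_{r+\alpha-1}+S_{\alpha-1}S_{r+1}\big).
\]
By H\"older's inequality, the two products are bounded by $(S_0S_{r+\alpha})^{1-\lambda}(S_\alpha S_r)^\lambda$, with $\lambda=1/\alpha$ and $\lambda=1-1/\alpha$ respectively. Young's inequality yields $\dot S_r\leq CS_\alpha S_r$. So every $S_r$ stays bounded, and the solution is global by Lemma~\ref{l:local}(b).

For the sharpness, apply Theorem~\ref{thm:main} to $\rho_*=1-\cos x$ and $u_*=-\sin x$. Here $u_*'+\aL\rho_*=0$ and $S_0=\overline\rho=1$. Both $S_0$ and $\overline\rho$ are continuous in the $C^2$-norm. So there are positive data with $e_0\equiv0$ and with $S_0/\overline\rho$ arbitrarily close to $1$ whose solutions break down. \qed

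\begin{remark}
Equation \eqref{e:film} dissipates the energy $|\rho|^2_{\dot H^{s/2}}$. The two theorems show that, at a fixed mean density, small energy guarantees global regularity if and only if $\alpha>3$. Indeed, for $\alpha>3$ the energy controls $S_0$. For $2<\alpha\leq3$, apply Theorem~\ref{thm:main} with $u_*=-\aA\rho_*'$ and
\[
\rho_*=\frac1{H_n}\sum_{k=1}^n\frac{1-\cos kx}k,\qquad H_n=\sum_{k=1}^n\frac1k .
\]
These densities have mean one, and $|\rho_*|^2_{\dot H^{1/2}}\simeq1/H_n\to0$.
\end{remark}

\end{document}
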